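\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}

\title[A length-free Haagerup inequality]{A Length-Free Haagerup Inequality and the Optimal Exponent in Kesten's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp quantitative form of Kesten's theorem. Let $G$ be a hyperbolic group, a mapping class group, or a finitely generated subgroup of $\GL_2$ over any field. If $\nu$ is a probability measure on $G$, and $\beta$ is the supremum of its masses on cosets of metabelian subgroups, then
\[
 \beta\le\|\lambda(\nu)\|\le C\,\beta^{1/2}\bigl(\log(e/\beta)\bigr)^{c},
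\]
where $C$ and $c$ depend only on $G$. In the free group both powers of $\beta$ are optimal and the logarithm cannot be removed.

We deduce that Haagerup's inequality holds for arbitrary finite sets, with the radius replaced by the largest intersection with such a coset. We also obtain nearly optimal bounds for multiplicative energy, for partial product sets, and for incidences of M\"obius transformations.
\end{abstract}

\maketitle

\section{Introduction}

Two classical theorems describe the norm of a convolution operator on a discrete group. Kesten's theorem \cite{Kesten} says that a probability measure carried by an amenable subgroup has norm one, so there is no cancellation. Haagerup's inequality \cite{Haagerup} says that, in a free group, a function supported in the ball $B_n$ has norm at most a polynomial in $n$ times its $\ell^2$-norm, so cancellation is almost as strong as possible. The second statement, known as property RD, extends to hyperbolic groups \cite{Jolissaint,Harpe} and to mapping class groups \cite{BM}. It is informative only for sets that are large compared with the lengths of their elements.

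The same restriction appears on the combinatorial side. In their work on the growth of approximate groups, Saks and Yehuda \cite{SY} study how far multiplication $U\times V\to UV$ can be from injective. For $U\subseteq B_n$ and $V\subseteq B_k$ in a hyperbolic group they bound the loss by a constant times $n+k+1$. Their examples attaining this bound are progressions in a cyclic subgroup. This suggests that the subgroups matter and the radius does not, and it leads to two questions.
\begin{itemize}
\item For an arbitrary finite set, or an arbitrary measure, is concentration on a coset of an amenable subgroup the only obstruction to square-root cancellation?
\item If so, how does the norm depend on the amount of concentration?
\end{itemize}
We answer both questions, up to logarithmic factors, for a large class of groups.

Write $\lambda$ for the left regular representation of a discrete group $G$. For a measure $\nu$ on $G$ and a finite set $S\subseteq G$, put
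\[
 \beta(\nu)=\sup_{g,H}\nu(gH),\qquad \mu(S)=\max_{g,H}|S\cap gH|,
\]
where $g\in G$ and $H$ ranges over the metabelian subgroups of $G$. Kesten's theorem gives $\|\lambda(\nu)\|\ge\beta(\nu)$.

\begin{definition}
The group $G$ has \emph{square-root decay with exponent $c$} if there is a constant $C$ such that
\[
 \|\lambda(\nu)\|\le C\,\beta^{1/2}\bigl(\log(e/\beta)\bigr)^c
\]
whenever $\nu$ is a measure of total mass at most $1$, $0<\beta\le1$, and $\beta(\nu)\le\beta$.
\end{definition}

Actions on products are always by isometries of each factor. An action on a metric space $X$ is \emph{uniformly proper} if, for each $r$, the cardinality of $\{g:d(z,gz)\le r\}$ is bounded independently of $z\in X$. Our main result is the following.

\begin{theorem}[Square-root decay]\label{thm:main}
The following groups have square-root decay.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Groups acting uniformly properly on a product of $k$ geodesic hyperbolic spaces of finite asymptotic dimension. Here one may take $c=12k$.
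\item Mapping class groups of closed orientable surfaces with finitely many punctures.
\item Finitely generated subgroups of $\GL_2(K)$, for any field $K$.
\end{enumerate}
The property passes to all subgroups and to overgroups of finite index.
\end{theorem}

Part (1) includes all hyperbolic groups \cite{Roe}, and cocompact lattices in products of rank one symmetric spaces and locally finite trees. Right-angled Artin groups embed in mapping class groups \cite{Koberda}, so the theorem covers every group that virtually embeds in one of them, such as the fundamental group of a compact special cube complex \cite{HW}. Part (3) includes Hilbert modular groups and $\mathrm{SL}_2(\mathbb Z[1/m])$, which do not have property RD. In a hyperbolic group one may use cyclic subgroups in place of metabelian ones, and in a mapping class group abelian subgroups \cite{BLM}, at the cost of changing $C$.

As far as we know, Theorem~\ref{thm:main} is new even for the free group. Its $\ell^2$ form is a Haagerup inequality in which no length function appears.

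\begin{theorem}[Length-free Haagerup inequality]\label{thm:haagerup}
Let $G$ have square-root decay with exponent $c$. There is a constant $C$ such that every function $f$ supported on a finite non-empty set $S\subseteq G$ satisfies
\[
 \|\lambda(f)\|\le C\,\mu(S)^{1/2}\bigl(\log(e|S|)\bigr)^{c+1/2}\,\|f\|_2 .
\]
\end{theorem}

In a hyperbolic group both $\mu(B_n)$ and $\log|B_n|$ are $O(n)$, so this contains property RD. It remains effective when the elements of $S$ are arbitrarily long. We show in Section~\ref{sec:consequences} that the factor $\mu(S)^{1/2}$ is attained and that some power of the logarithm is necessary.

An operator norm bound controls all coincidences among products, including those that involve only a small proportion of the pairs.

\begin{theorem}[Incidences and collisions]\label{thm:counting}
Let $G$ have square-root decay with exponent $c$ and constant $C$. For a finite non-empty set $U\subseteq G$, put
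\[
 M=C^2\mu(U)\bigl(\log(e|U|/\mu(U))\bigr)^{2c}.
\]
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $G$ acts on a set $\Omega$ with amenable stabilizers, then for all finite $A,B\subseteq\Omega$,
\[
 |\{(u,a)\in U\times A: ua\in B\}|\le\bigl(M|U||A||B|\bigr)^{1/2}.
\]
\item For every finite non-empty $V\subseteq G$, the equation $uv=u'v'$ has at most $M|U||V|$ solutions with $u,u'\in U$ and $v,v'\in V$. Hence any set of $\theta|U||V|$ pairs in $U\times V$ has at least $\theta^2|U||V|/M$ distinct products.
\end{enumerate}
\end{theorem}

Part (1) applies in particular to a finitely generated subgroup of $\GL_2(K)$ acting on the projective line.

The closest earlier work on arbitrary finite sets is that of Razborov \cite{Razborov}. He proved that $|A^3|\ge|A|^2/(\log|A|)^{O(1)}$ for a finite non-commuting subset of a free group, by counting collisions and treating periodic words separately. Safin \cite{Safin} removed the logarithm, and Delzant and Steenbock \cite{DS} extended the result to hyperbolic groups. These theorems bound the sizes of triple and higher products, and do not bound operator norms. Becker and Breuillard \cite{BB} prove a spectral gap for measures on linear groups that are not concentrated on a coset. Their theorem holds in every dimension with uniform constants, but it does not give the square-root exponent. Our constants depend on the group.

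The proof refines the centroid argument for property RD; see \cite{Haagerup,BM,Sapir}. That argument guesses where the center of a triangle lies along one side, and pays for the length of the side. We replace the guess by a binary search among the quantiles of $\nu$, in the manner of a segment tree. The search need not locate the center. What it always finds is a segment along which the relevant group elements slide by a small fraction of its length. The principle that such elements nearly commute is the one used in \cite{Razborov,Safin,DS}.

We have not optimized the exponent $c$, and for complete products of subsets of balls the bound of \cite{SY} is sharper than Theorem~\ref{thm:counting}. We do not know whether $\mathrm{SL}_3(\mathbb Z)$ satisfies an analogous inequality, with amenable subgroups in place of metabelian ones.

\section{Preliminaries}

\subsection{Convolution operators}

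The matrix of $\lambda(f)$ on $\ell^2(G)$ has entry $f(xy^{-1})$ in row $x$ and column $y$. We use the following standard facts; see \cite[Appendices F and G]{BHV}.

If $|f|\le f'$, then $\|\lambda(f)\|\le\|\lambda(f')\|$. The norm is unchanged by translating $f$, and it may be computed in any subgroup containing the support of $f$. If $f\ge0$ is supported in an amenable subgroup, then $\|\lambda(f)\|=\|f\|_1$. If $\pi$ is the permutation representation of an action with amenable stabilizers, then $\|\pi(f)\|\le\|\lambda(f)\|$.

The first three facts give $\|\lambda(\nu)\|\ge\beta(\nu)$. Note also that a set $gHg'$ is a left coset of a conjugate of $H$.

\begin{proposition}\label{prop:permanence}
Square-root decay passes to subgroups and to overgroups of finite index.
\end{proposition}

\begin{proof}
Let $G_0\le G$. A coset of a metabelian subgroup $H\le G$ meets $G_0$ in the empty set or in a coset of $H\cap G_0$. This proves the first assertion. For the second, split a measure on $G$ along the finitely many cosets of $G_0$, translate each piece into $G_0$, and apply the triangle inequality.
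\end{proof}

\subsection{Gromov products and aligned sequences}

Let $X$ be a geodesic metric space, and write $[u,v]$ for a geodesic from $u$ to $v$, chosen once and for all. Set
\[
 (u\mid v)_e=\tfrac12\bigl(d(e,u)+d(e,v)-d(u,v)\bigr).
\]
We assume that $X$ is $\delta$-hyperbolic, in the sense that
\[
 (u\mid v)_e\ge\min\{(u\mid w)_e,(w\mid v)_e\}-\delta
\]
for all $e,u,v,w$. Repeated bisection of a chain gives
\begin{equation}\label{eq:chain}
 (z_0\mid z_l)_e\ge\min_i\,(z_{i-1}\mid z_i)_e-\delta\lceil\log_2l\rceil .
\end{equation}

Until the end of Section~\ref{sec:reduction}, implied constants depend only on $X$ and on the implied constants in the hypotheses. Each statement is applied a bounded number of times, so the final constants depend only on $X$.

A sequence $(z_0,\dots,z_m)$ of bounded length is \emph{aligned} if
\[
 \sum_i d(z_{i-1},z_i)\le d(z_0,z_m)+O(1).
\]
By the triangle inequality, alignment survives reversing the sequence, passing to a subsequence, and moving each point by $O(1)$. It also survives inserting a point $w$ between $z_{i-1}$ and $z_i$, provided $(z_{i-1},w,z_i)$ is aligned. A \emph{center} of $p,q,r$ is a point $c$ such that $(p,c,q)$, $(p,c,r)$ and $(q,c,r)$ are aligned.

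The following facts are clear in a tree. They hold in $X$ because boundedly many points, with the geodesics between them, can be approximated by a tree with error $O(1)$ \cite{Gromov}.
\begin{enumerate}[label=(H\arabic*)]
\item If $(e,u,v)$ is aligned, then $u$ is within $O(1)$ of the point of $[e,v]$ at distance $\min\{d(e,u),d(e,v)\}$ from $e$. In particular, if $(e,a,v)$ is also aligned and $d(e,u)\le d(e,a)$, then $(u,a,v)$ is aligned.
\item If $0\le t\le(u\mid v)_e$, then the points of $[e,u]$ and $[e,v]$ at distance $t$ from $e$ are within $O(1)$ of each other.
\item The points of $[p,q]$ and $[p,r]$ at distance $(q\mid r)_p$ from $p$ are centers of $p,q,r$. Any two centers are within $O(1)$ of each other.
\end{enumerate}

We also need Gromov's tree approximation for large sets, in the following form.

\begin{lemma}[Ordering a finite set]\label{lem:order}
Let $e\in X$, and let $P\subseteq X$ have at most $2^n$ points. There is a linear order on $P$ such that, whenever $z\le w\le z'$,
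\[
 \min\{(z\mid w)_e,(w\mid z')_e\}\ge(z\mid z')_e-n\delta .
\]
\end{lemma}

\begin{proof}
For each $t$, form a graph on $P$ by joining two points when their Gromov product is at least $t$. The partitions of $P$ into components become finer as $t$ increases. Hence $P$ can be ordered so that every component, for every $t$, is an interval.

Take $t=(z\mid z')_e$. Then $z,w,z'$ lie in one component. If $w\ne z$, they are joined by a path with fewer than $2^n$ edges, and \eqref{eq:chain} applies. If $w=z$, then $(z\mid w)_e=d(e,z)\ge t$. The same argument applies to $z'$.
\end{proof}

\subsection{Asymptotic dimension}

We use finite asymptotic dimension only through the following consequence. For each $r$, the space $X$ is covered by finitely many families $\mathcal U_0,\dots,\mathcal U_d$ of uniformly bounded sets, such that distinct members of one family are more than $r$ apart.

\section{Reduction to flat sets}\label{sec:reduction}

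\subsection{Strategy}

In this section the action of $G$ is arbitrary. We bound the norm of a measure by its mass on sets that look commutative from one point of the space. A word in a set of letters and their inverses is \emph{balanced} if each letter has exponent sum zero.

\begin{definition}
Let $G$ act on $X$ by isometries. A set $Y\subseteq G$ is \emph{$\rho$-flat in $X$} if there is a point $z\in X$ with the following property. For each $s_0\in Y$, every balanced word of length at most $40$ in the elements of $Ys_0^{-1}$ moves $z$ by at most $\rho$.
\end{definition}

Subsets of $\rho$-flat sets are $\rho$-flat.

Fix a finitely supported measure $\nu$ on $G$ of total mass at most $1$. Fix $0<\eta\le1/2$, and put
\[
 n=\lceil\log_2(1/\eta)\rceil+1 .
\]
A \emph{configuration} is a finite non-empty set $E$ of triples $(s,x,y)\in G^3$ with $x=sy$ and $\nu(s)>0$. Let $S_E$ be the set of elements $s$ occurring in $E$. Let $A_E$ be the matrix with entry $\nu(s)$ in row $x$ and column $y$ for $(s,x,y)\in E$, and with all other entries zero. Define
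\[
 \kappa(E)=\frac{\|A_E\|}{\nu(S_E)^{1/2}} .
\]
Then $\|\lambda(\nu)\|=\sup_E\|A_E\|\le\sup_E\kappa(E)$. We call $E$ \emph{negligible} if $\kappa(E)^2\le\eta$.

\begin{lemma}[Main lemma]\label{lem:main}
Let $X$ be a geodesic hyperbolic space of finite asymptotic dimension. There are constants $\rho(X)$ and $C(X)$ such that the following holds for every isometric action of $G$ on $X$, and all $\nu$ and $\eta$ as above. Every configuration $E$ contains a configuration $E'$ such that
\[
 \kappa(E)\le C(X)\,n^{12}\,\kappa(E'),
\]
and either $E'$ is negligible or $S_{E'}$ is $\rho(X)$-flat in $X$.
\end{lemma}

We first record the form in which the lemma will be applied.

\begin{theorem}[Reduction to flat sets]\label{thm:reduction}
Let $G$ act by isometries on geodesic hyperbolic spaces $X_1,\dots,X_k$ of finite asymptotic dimension. Suppose that, for some $N$, every finite subset of $G$ that is $\rho(X_i)$-flat in $X_i$ for all $i$ is covered by $N$ cosets of metabelian subgroups. Then $G$ has square-root decay with exponent $12k$.
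\end{theorem}

\begin{proof}[Proof assuming Lemma~\ref{lem:main}]
By truncation we may assume that $\nu$ is finitely supported. Let $\beta(\nu)\le\beta\le1$, and take $\eta=\beta/2$, so that $n=O(\log(e/\beta))$.

Starting from any $E$, apply Lemma~\ref{lem:main} to $X_1,\dots,X_k$ in turn, and stop if a negligible configuration appears. We obtain $E'$ with $\kappa(E)\le Cn^{12k}\kappa(E')$. If $E'$ is negligible, then $\kappa(E')^2\le\beta$. Otherwise $S_{E'}$ is flat in every factor. Since $\|A_{E'}\|\le\nu(S_{E'})$, we get $\kappa(E')^2\le\nu(S_{E'})\le N\beta$.
\end{proof}

To prove the main lemma we attach to $(s,x,y)$ the triangle with vertices $o,so,xo$, whose sides correspond to $s$, $x$ and $y$. Information shared by two sides can be frozen without loss. We show that, at logarithmic cost, a shared point can be inserted between any two suitably placed points. Four such insertions force the elements $s$ to slide along a common segment.

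\subsection{Splitting configurations}

\begin{lemma}\label{lem:split}
Let $E$ be a configuration.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $E$ is partitioned into $m$ parts, then $\kappa(E)\le m\,\kappa(E')$ for one of the parts $E'$.
\item Let $\omega$ be a function on $E$ that can be written as a function of $s$ alone, and also as a function of $x$ alone. Then $\kappa(E)\le\kappa(E')$ for some level set $E'$ of $\omega$.
\item If, for each $x$, the elements $s$ occurring with $x$ have total mass at most $\eta$, then $E$ is negligible.
\end{enumerate}
Statements \textup{(2)} and \textup{(3)} also hold with $y$ in place of $x$.
\end{lemma}

\begin{proof}
Part (1) is the triangle inequality. In (2), the matrices of the level sets $E_\omega$ occupy disjoint sets of rows, and the sets $S_{E_\omega}$ partition $S_E$. Therefore
\[
 \|A_E\|^2\le\sum_\omega\|A_{E_\omega}\|^2\le\max_\omega\kappa(E_\omega)^2\sum_\omega\nu(S_{E_\omega})=\max_\omega\kappa(E_\omega)^2\,\nu(S_E).
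\]
In (3), the row sums of $A_E$ are at most $\eta$ and the column sums are at most $\nu(S_E)$. The Schur test gives $\|A_E\|^2\le\eta\,\nu(S_E)$. For the versions with $y$, exchange rows and columns.
\end{proof}

We say that a property \emph{may be assumed at cost $m$} if the current configuration $E$ contains a configuration $E'$, with $\kappa(E)\le m\kappa(E')$, that either is negligible or has the property. In the first case we stop, and in the second we replace $E$ by $E'$. All the properties we use pass to subsets, so these steps can be performed in succession, and their costs multiply.

An object is \emph{constant} if it is the same for all triples of the current configuration. Thus Lemma~\ref{lem:split}(2) says that a function of $s$ which is also a function of $x$ may be assumed constant at cost $1$. The remaining lemmas of this subsection and the next hold equally with $y$ in place of $x$.

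\begin{lemma}[Binary search]\label{lem:dyadic}
Let $i$ be a function of $s$ and $j$ a function of $x$, both with values in $\{0,\dots,2^n-1\}$. At cost $n+1$ we may assume that there is a constant integer $m$ with $\min\{i,j\}\le m\le\max\{i,j\}$.
\end{lemma}

\begin{proof}
Let $I$ be the smallest dyadic interval containing $i$ and $j$. Its length has $n+1$ possible values, so at cost $n+1$ the length is constant. Then $I$ is determined by $i$, and also by $j$, so at cost $1$ it is constant. If $I$ is a single point, let $m$ be that point. Otherwise $i$ and $j$ lie in different halves of $I$, and we let $m$ be the first point of the upper half.
\end{proof}

\begin{lemma}[Separating numbers]\label{lem:separate}
Let $\varphi\le\psi$ be real functions on $E$, one of them a function of $s$ and the other a function of $x$. At cost $O(n)$ we may assume that $\varphi\le\theta\le\psi$ for a constant $\theta$.
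\end{lemma}

\begin{proof}
After passing to $-\psi\le-\varphi$ if necessary, $\varphi$ is the function of $s$. Choose greedily values $\theta_0<\dots<\theta_l$ of $\varphi$, starting with its minimum and ending with its maximum, such that
\[
 \nu\{s\in S_E:\theta_{m}<\varphi(s)<\theta_{m+1}\}\le\eta\qquad(0\le m<l)
\]
and $l+1\le1/\eta+2\le2^n$. Let $i(s)$ be the least index with $\theta_i\ge\varphi(s)$, and let $j(x)$ be the greatest index with $\theta_j\le\psi(x)$.

If $i>j$, then $\theta_j<\varphi(s)\le\psi(x)<\theta_{j+1}$. By Lemma~\ref{lem:split}(3), the triples with $i>j$ form a negligible configuration, if there are any. So at cost $2$ we may assume that $i\le j$. Lemma~\ref{lem:dyadic} gives a constant $m$ between them, and we take $\theta=\theta_m$.
\end{proof}

\subsection{Inserting constant points}

In this subsection $e\in X$ is constant, and Gromov products are based at $e$.

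\begin{lemma}[A common geodesic]\label{lem:spine}
Let $u\in X$ be a function of $s$, and let $v\in X$ be a function of $x$. At cost $O(n)$ we may assume that there is a constant point $w$ with
\[
 (u\mid v)=\min\{(u\mid w),(v\mid w)\}+O(n).
\]
\end{lemma}

\begin{proof}
To a triple $(s,x,y)\in E$ assign the \emph{depth} $t=(u(s)\mid v(x))$ and the \emph{shadow}
\[
 \{s'\in S_E:(u(s')\mid v(x))\ge t\}.
\]
The shadow contains $s$, and for fixed $x$ the shadows are nested. By Lemma~\ref{lem:split}(3), the triples whose shadow has mass at most $\eta$ may be discarded at cost $2$. We do not redefine the shadows afterwards.

Go through the remaining triples in order of decreasing depth, and keep a shadow if it is disjoint from all the shadows kept earlier. Fewer than $1/\eta$ shadows are kept. Choose one element $s'$ from each of them, and let $P$ be the set of the resulting points $u(s')$.

Consider a triple of depth $t$. Its shadow meets a kept shadow, belonging to a triple $(s_1,x_1,y_1)$ of depth at least $t$. Let $s_2$ lie in both shadows, and let $z\in P$ be the point chosen from the kept one. Consecutive points of the chain $z,\,v(x_1),\,u(s_2),\,v$ have Gromov product at least $t$. Hence
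\[
 (z\mid v)\ge t-2\delta,\qquad (z\mid u)\ge t-3\delta .
\]

Let $u^*\in P$ maximize the product with $u$, and let $v^*\in P$ maximize the product with $v$, with ties broken by a fixed rule. Then $u^*$ is a function of $s$, and $v^*$ is a function of $x$. The products $(u\mid u^*)$ and $(v\mid v^*)$ are at least $t-3\delta$, and therefore $(u^*\mid v^*)\ge t-5\delta$.

Order $P$ as in Lemma~\ref{lem:order}. By Lemma~\ref{lem:dyadic}, at cost $n+1$ we may assume that a constant $w\in P$ lies between $u^*$ and $v^*$. Then $(u^*\mid w)$ and $(v^*\mid w)$ are at least $t-(n+5)\delta$. It follows that $(u\mid w)$ and $(v\mid w)$ are at least $t-(n+6)\delta$. The opposite inequality $t\ge\min\{(u\mid w),(v\mid w)\}-\delta$ is hyperbolicity.
\end{proof}

The error $O(n)$ in this lemma is too large for our purposes. The next lemma has bounded error.

\begin{lemma}[Interpolation]\label{lem:interpolate}
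Suppose that $(e,u,v)$ is aligned for every triple in $E$, where one of $u,v$ is a function of $s$ and the other is a function of $x$. At cost $O(n^2)$ we may assume that there is a constant point $a$ such that $(u,a,v)$ is aligned.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spine}, whose conclusion is symmetric in $u$ and $v$. By alignment,
\[
 d(e,u)\le(u\mid v)+O(1)\le(v\mid w)+O(n).
\]
At cost $2$, one of the following two cases holds throughout the configuration.

Suppose first that $d(e,u)\le(v\mid w)$. By Lemma~\ref{lem:separate}, at cost $O(n)$ there is a constant $\theta$ with $d(e,u)\le\theta\le(v\mid w)$. Let $a$ be the point of $[e,w]$ at distance $\theta$ from $e$. It is constant. By (H2) the sequence $(e,a,v)$ is aligned, and by (H1) so is $(u,a,v)$.

Suppose next that $0<d(e,u)-(v\mid w)\le O(n)$. At cost $O(n)$ the integer $\lfloor d(e,u)\rfloor-\lfloor(v\mid w)\rfloor$ is constant, and then $\lfloor d(e,u)\rfloor$ is determined by $v$. By (H1), there is a point $u'$ on $[e,v]$, determined by $v$, with $d(u,u')\le r$ for some $r=O(1)$.

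Take families $\mathcal U_0,\dots,\mathcal U_d$ of uniformly bounded sets covering $X$, with distinct members of a family more than $2r$ apart. At cost $d+1$ we may assume that $u$ always lies in a member $U$ of one fixed family. The set $U$ is determined by $u$. It is also determined by $u'$, being the only member of that family within distance $r$ of $u'$. So at cost $1$ it is constant. Any fixed $a\in U$ satisfies $d(a,u)=O(1)$, and hence $(u,a,v)$ is aligned.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Fix $o\in X$, and attach to each triple $(s,x,y)$ the points
\[
 p=o,\qquad q=so,\qquad r=xo=s(yo).
\]
Let $z$ be a point depending on the triple. We say that $z$ is \emph{known to $s$} if it is a function of $s$, and \emph{known to $x$} if it is a function of $x$. We say that it is \emph{known to $y$} if $s^{-1}z$ is a function of $y$. Thus $r$ is known to both $x$ and $y$. If $a,b$ are constant, then $a$ and $sb$ are known to $s$; this includes $p$ and $q$.

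Lemma~\ref{lem:interpolate} provides two moves, each of cost $O(n^2)$. The second comes from applying the version with $y$ to $o,s^{-1}u,s^{-1}v$.
\begin{itemize}
\item[(L)] If $(p,u,v)$ is aligned, and one of $u,v$ is known to $s$ and the other to $x$, then we may assume that $(u,a,v)$ is aligned for a constant $a$.
\item[(R)] If $(q,u,v)$ is aligned, and one of $u,v$ is known to $s$ and the other to $y$, then we may assume that $(u,sb,v)$ is aligned for a constant $b$.
\end{itemize}

\subsubsection*{Step 1: locating the center}
Put $\alpha=(q\mid r)_p$. By Lemma~\ref{lem:spine}, at cost $O(n)$ the number $\alpha$ is within $O(n)$ of the minimum of $(q\mid w)_p$ and $(r\mid w)_p$, where $w$ is constant. At a further cost $O(n)$, the same term always attains the minimum, and the difference between its integer part and $\lfloor\alpha\rfloor$ is constant. Then $\lfloor\alpha\rfloor$ is a function of $s$ or a function of $x$. By (H3), a center of $p,q,r$ is known to $s$ or to $x$.

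Repeat this for the triangle $o,s^{-1}o,yo$, which is the translate of $q,p,r$ by $s^{-1}$. At total cost $O(n^4)$ we are in one of the following cases.
\begin{itemize}
\item[(a)] A center is known to $s$.
\item[(b)] A center is known to $x$, and a center is known to $y$.
\end{itemize}
Centers are within $O(1)$ of each other, so we write $c$ for any of them in statements about alignment.

\subsubsection*{Step 2: interlacing}
We use four moves, of total cost $O(n^8)$, to find constant points $a_1,a_2,b_1,b_2,b_3$ such that
\begin{equation}\label{eq:interlace}
 (sb_1,\ a_1,\ sb_2,\ a_2,\ sb_3)\quad\text{is aligned for all }s\in S_E .
\end{equation}

In case (a), every new point is inserted between $c$ and $r$. The sequence obtained is therefore aligned when preceded by either $p$ or $q$.
\begin{enumerate}[label=(\roman*)]
\item Move (L), applied to $(p,c,r)$, inserts $a_1$ between $c$ and $r$.
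\item Move (R), applied to $(q,a_1,r)$, inserts $sb_2$ between $a_1$ and $r$.
\item Move (L), applied to $(p,sb_2,r)$, inserts $a_2$ between $sb_2$ and $r$.
\item Move (R), applied to $(q,a_2,r)$, inserts $sb_3$ between $a_2$ and $r$.
\end{enumerate}
Each time the middle point is known to $s$, and $r$ is known to $x$ and $y$. Now $(q,c,a_1,sb_2,a_2,sb_3,r)$ is aligned, which gives \eqref{eq:interlace} with $b_1=o$.

In case (b), we insert points into the aligned sequence $(p,c,q)$. We use the center known to $x$ for (L), and the center known to $y$ for (R).
\begin{enumerate}[label=(\roman*)]
\item Move (L), applied to $(p,c,q)$, inserts $a_2$ between $c$ and $q$.
\item Move (R), applied to $(q,c,p)$, inserts $sb_1$ between $c$ and $p$.
\item Move (L), applied to $(p,sb_1,c)$, inserts $a_1$ between $sb_1$ and $c$.
\item Move (R), applied to $(q,a_2,c)$, inserts $sb_2$ between $a_2$ and $c$.
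\end{enumerate}
Now $(p,sb_1,a_1,c,sb_2,a_2,q)$ is aligned, which gives \eqref{eq:interlace} with $b_3=o$.

\subsubsection*{Step 3: sliding}
Put $\ell=d(a_1,a_2)$ and $D=d(b_1,b_2)$. By \eqref{eq:interlace},
\[
 d(sb_1,a_1)=D-d(a_1,sb_2)+O(1),\qquad 0\le d(a_1,sb_2)\le\ell+O(1).
\]
So we can choose $\tau(s)\in[D-\ell,D]$ with $\tau(s)=d(sb_1,a_1)+O(1)$. At cost $100$ we may assume that $\tau$ varies by at most $\ell/100$ on $S_E$.

Let $\gamma:[0,\ell]\to X$ parametrize $[a_1,a_2]$ by arc length. Let $\sigma$ parametrize $[b_1,b_3]$ by arc length starting at time $0$, and extend it to $\mathbb R$ by making it constant beyond each endpoint. For $t\in[0,\ell]$, the sequence $(sb_1,a_1,\gamma(t),a_2,sb_3)$ is aligned. Hence (H1) gives
\[
 d\bigl(\gamma(t),\,s\sigma(\tau(s)+t)\bigr)=O(1).
\]

Fix $s_0\in S_E$. For $g=ss_0^{-1}$ with $s\in S_E$, put $\Delta(g)=\tau(s_0)-\tau(s)$. Applying the last estimate to both $s$ and $s_0$, we get
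\[
 d\bigl(g^{\pm1}\gamma(t),\,\gamma(t\pm\Delta(g))\bigr)=O(1)
\]
whenever both parameters lie in $[0,\ell]$.

Apply a word of length at most $40$ in these elements to $z=\gamma(\ell/2)$, one letter at a time. Since $|\Delta(g)|\le\ell/100$, the parameter never leaves $[0,\ell]$. If the word is balanced, the parameter ends at $\ell/2$, and so the word moves $z$ by $O(1)$. Thus $S_E$ is $O(1)$-flat in $X$. The total cost is $O(n^{12})$.\qed

\section{Square-root decay for uniformly proper actions}

We give products the maximum metric. For an action on $X$, write
\[
 F(z,r)=\{g\in G:d(z,gz)\le r\}.
\]

\subsection{Flat sets are nearly nilpotent}

The argument is modeled on B.~H.~Neumann's treatment of groups with boundedly many commutators.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)}]
Let $Y$ be a non-empty set that is $\rho(X_i)$-flat in each factor $X_i$, with respect to a point $z_i$. Put $z=(z_i)$ and $F=F(z,\max_i\rho(X_i))$. By uniform properness, $|F|\le N$ for some $N$ independent of $Y$.

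Fix $s_0\in Y$, and put
\[
 A=Ys_0^{-1},\qquad T=\{[u,v]:u,v\in A^{-1}A\}.
\]
For $g\in A$ and $t\in T$, the element $gtg^{-1}$ is a balanced word of length $10$, so it lies in $F$. Since $1\in A$, we also have $T\subseteq F$. Each $g\in A$ therefore defines a map $T\to F$ by conjugation, and there are at most $N^N$ such maps.

Let $A'$ be a class of elements defining the same map, and let $H=\langle A'^{-1}A'\rangle$. Every generator of $H$ commutes with $T$, and $T$ contains the commutators of these generators. Hence $H$ is nilpotent of class at most $2$, and in particular metabelian. The class $A'$ lies in one coset of $H$. So $Y$ is covered by $N^N$ cosets of metabelian subgroups, and Theorem~\ref{thm:reduction} applies.
\end{proof}

\subsection{Mapping class groups}

For mapping class groups the known results describe one orbit in a product of hyperbolic spaces. The next lemma extends properness from that orbit to the whole product.

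\begin{lemma}[Median orbits]\label{lem:median}
Let $G$ act on a product $X=X_1\times\dots\times X_k$ of geodesic hyperbolic spaces, and let $o=(o_i)\in X$. Suppose that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $F(o,r)$ is finite for every $r$;
\item for all $g_1,g_2,g_3\in G$ there is $m\in G$ such that, for each $i$, the point $mo_i$ is a center of $g_1o_i,g_2o_i,g_3o_i$, with a uniform constant.
\end{enumerate}
Then the action on $X$ is uniformly proper.
\end{lemma}

\begin{proof}
Let $Z_j$ be the set of points of $X$ whose first $j$ coordinates agree with those of some point of $Go$. We show by downward induction on $j$ that, for every $r$, the cardinality of $F(z,r)$ is bounded on $Z_j$. The case $j=k$ follows from (i) by conjugation, and the case $j=0$ is the lemma. In this proof, implied constants may depend on the action and on $r$.

Let $z\in Z_{j-1}$ agree with $ho$ in its first $j-1$ coordinates. Let $A\subseteq F(z,r)$ be finite and non-empty. For $a\in A$ put $w_a=aho_j$, and base Gromov products in $X_j$ at $z_j$.

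Choose $a_1,a_2\in A$ minimizing $(w_{a_1}\mid w_{a_2})$. After exchanging them if necessary, the set
\[
 A'=\{a\in A:(w_a\mid w_{a_1})\ge(w_a\mid w_{a_2})\}
\]
contains at least half of $A$. Choose $a_3\in A'$ minimizing $t=(w_{a_3}\mid w_{a_1})$. Then $t$ is the largest of the three Gromov products among $w_{a_1},w_{a_2},w_{a_3}$. In a rooted tree, the center of three points is the deepest of their branch points. By tree approximation, the point $c$ of $[z_j,w_{a_1}]$ at distance $t$ from $z_j$ is therefore a center of these three points.

For $a\in A'$ we have $(w_a\mid w_{a_1})\ge t$, so $(z_j,c,w_a)$ is aligned by (H2). Since $a^{-1}$ moves $z_j$ by at most $r$, the sequence $(z_j,a^{-1}c,ho_j)$ is aligned and $d(z_j,a^{-1}c)=t+O(1)$. By (H1), the points $a^{-1}c$ with $a\in A'$ are within $O(1)$ of each other. Thus every element of $A'a_3^{-1}$ moves $c$ by $O(1)$.

Apply (ii) to $a_1h,a_2h,a_3h$ to obtain $m$. Then $d(mo_j,c)=O(1)$. For $i<j$, the three points $a_lho_i=a_lz_i$ lie within $r$ of $z_i$, so $d(mo_i,z_i)=O(1)$. Elements of $A'a_3^{-1}$ move every $z_i$ by at most $2r$. Hence they move the point
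\[
 (mo_1,\dots,mo_j,z_{j+1},\dots,z_k)\in Z_j
\]
by $O(1)$. The induction hypothesis bounds $|A'|$, and therefore $|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)}]
If the surface is not hyperbolic, its mapping class group is finite or virtually free, and part (1) applies. Otherwise we use the following results.

Bestvina, Bromberg and Fujiwara construct a subgroup $G$ of finite index that acts on finitely many quasi-trees of curve graphs $X_1,\dots,X_k$ \cite[Theorem~C and Proposition~5.8]{BBF}. These spaces are geodesic and hyperbolic, and they have finite asymptotic dimension, by \cite[Theorems A and B]{BBF} and the finiteness of the asymptotic dimension of curve graphs \cite{BF}. Hagen and Petyt prove that, for a suitable choice of the parameter in the construction, there is an equivariant quasi-isometric embedding $G\to\prod_iX_i$ that is quasimedian \cite[Theorem~3.1]{HP}. This means that it sends the coarse median of three elements to within a bounded distance of the coordinatewise center of their images.

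These are hypotheses (i) and (ii) of Lemma~\ref{lem:median}. Part (1) applies to $G$, and Proposition~\ref{prop:permanence} completes the proof.
\end{proof}

\section{Square-root decay for subgroups of $\GL_2$}

Here the actions are not uniformly proper, and we recognize flat sets by their traces. The first lemma is a form of the discrete embeddability of fields, due to Guentner, Higson and Weinberger \cite{GHW} and Guentner, Tessera and Yu \cite{GTY}. We include the short proof.

\begin{lemma}\label{lem:places}
Let $R$ be a finitely generated integral domain. There are a field $L\supseteq R$ and a finite set $\mathcal V$ of discrete valuations of $L$ with the following property. For every $B$ there is a finite set $\mathcal I$ of embeddings $L\to\mathbb C$, empty in positive characteristic, such that for every $B'$ the set
\[
 \{a\in R:\ v(a)\ge-B\ \text{for all }v\in\mathcal V,\ \ |\iota(a)|\le B'\ \text{for all }\iota\in\mathcal I\}
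\]
is finite.
\end{lemma}

\begin{proof}
Choose a transcendence basis $t_1,\dots,t_d$ of the fraction field of $R$. Let $R_0$ be the polynomial ring in these elements over $\mathbb Z$ or $\mathbb F_p$, according to the characteristic, and let $K_0$ be its fraction field. Let $L$ be a finite normal extension of $K_0$ containing $R$. There is a non-zero $h\in R_0$ such that every element of $R$ is integral over $R_0[1/h]$.

Consider the valuations of $K_0$ given by the irreducible factors of $h$ and, if $d>0$, by the negative of the total degree. Let $\mathcal V$ consist of all their extensions to $L$.

Suppose that $a\in R$ and $v(a)\ge-B$ for all $v\in\mathcal V$. The conjugates of $a$ satisfy the same bounds. The coefficients of its minimal polynomial over $K_0$ lie in $R_0[1/h]$, and their valuations are bounded below in terms of $B$. They therefore lie in
\[
 \Lambda=h^{-m}\{f\in R_0:\deg f\le m\}
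\]
for some $m$ depending only on $R$ and $B$. In positive characteristic $\Lambda$ is finite, and we are done.

In characteristic zero, points of $\mathbb C^d$ with algebraically independent coordinates are Zariski dense. So finitely many embeddings $K_0\to\mathbb C$ together embed the finitely generated abelian group $\Lambda$ as a discrete subgroup of some $\mathbb C^b$. Let $\mathcal I$ consist of all their extensions to $L$. If $|\iota(a)|\le B'$ for all $\iota\in\mathcal I$, then the coefficients lie in a bounded part of this discrete subgroup. Only finitely many minimal polynomials can occur.
\end{proof}

\begin{lemma}[Few traces]\label{lem:traces}
Let $A\subseteq\GL_2(L)$. Suppose that all balanced words of length at most $40$ in the elements of $A$ have trace in a finite set $\Phi$. Then $A$ is covered by $\max\{2,|\Phi|^{16}\}$ cosets of metabelian subgroups.
\end{lemma}

\begin{proof}
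If all commutators of elements of $A$ are scalar, then $\langle A\rangle$ is nilpotent of class at most $2$. Otherwise let $t$ be a non-scalar commutator of two elements of $A$, and put $T=\{gtg^{-1}:g\in A\}$. We work over an algebraic closure of $L$.

Suppose that $T$ has a common eigenline $\mathcal L$. For each $g\in A$, the line $g^{-1}\mathcal L$ is an eigenline of $t$, and $t$ has at most two eigenlines. So $A$ lies in two cosets of the stabilizer of $\mathcal L$, which is metabelian.

Otherwise, by Burnside's theorem, $T$ generates the algebra of all $2\times2$ matrices. The span of the products of at most $l$ elements of $T$ grows strictly with $l$ until it is the whole algebra. Hence there is a basis $e_1,\dots,e_4$ consisting of products of at most three elements of $T$. These are balanced words of length at most $18$. For $g\in A$, the sixteen numbers
\[
 \tr(ge_ig^{-1}e_j)
\]
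are traces of balanced words of length at most $38$, so they lie in $\Phi$. The trace form is non-degenerate, so they determine the matrices $ge_ig^{-1}$, and hence determine $g$ up to a scalar. Thus $A$ lies in $|\Phi|^{16}$ cosets of the group of scalars.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(3)}]
Let $G\le\GL_2(K)$ be finitely generated. Apply Lemma~\ref{lem:places} to the ring $R$ generated by the entries of the elements of $G$, which is finitely generated.

Each $v\in\mathcal V$ gives an action of $G$ on a tree $X_v$ \cite[Chapter II]{Serre}. An element $g$ of determinant $1$ has translation length $\max\{0,-2v(\tr g)\}$ on this tree, when $v$ is normalized to have value group $\mathbb Z$. Put $B=\max_v\rho(X_v)$, or $B=0$ if $\mathcal V$ is empty, and take the corresponding set $\mathcal I$.

Each $\iota\in\mathcal I$ gives an action of $G$ on $\mathbb H^3$. An element $g$ of determinant $1$ that moves some point by at most $\rho$ satisfies $|\iota(\tr g)|\le2e^{\rho/2}$. Trees and $\mathbb H^3$ have finite asymptotic dimension.

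Let $Y\subseteq G$ be flat for all these actions, with the constants of Lemma~\ref{lem:main}, and let $s_0\in Y$. A balanced word of length at most $40$ in $Ys_0^{-1}$ has determinant $1$. By the preceding estimates and Lemma~\ref{lem:places}, its trace lies in a finite set $\Phi$ independent of $Y$. By Lemma~\ref{lem:traces}, $Y$ is covered by boundedly many cosets of metabelian subgroups, and we may intersect these cosets with $G$. Theorem~\ref{thm:reduction} now applies.
\end{proof}

Together with Proposition~\ref{prop:permanence}, this proves Theorem~\ref{thm:main}.

\section{Finite sets and sharpness}\label{sec:consequences}

\subsection{The Haagerup inequality and counting}

Let $G$ have square-root decay with exponent $c$ and constant $C$. For the uniform measure on a finite non-empty set $U$ we have $\beta=\mu(U)/|U|$. Hence
\begin{equation}\label{eq:indicator}
 \|\lambda(1_U)\|\le C\bigl(\mu(U)|U|\bigr)^{1/2}\bigl(\log(e|U|/\mu(U))\bigr)^c .
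\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:haagerup}]
We may assume that $f\ge0$. List $S$ so that the values satisfy $f_1\ge f_2\ge\cdots$. For $0\le l\le\log_2|S|$, let $U_l$ consist of the elements with index in $[2^l,2^{l+1})$. Then $f\le\sum_lf_{2^l}1_{U_l}$, so \eqref{eq:indicator} gives
\[
 \|\lambda(f)\|\le C\mu(S)^{1/2}\bigl(\log(e|S|)\bigr)^c\sum_l2^{l/2}f_{2^l}.
\]
By monotonicity, $\sum_l2^lf_{2^l}^2\le2\|f\|_2^2$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counting}]
Inequality \eqref{eq:indicator} says that $\|\lambda(1_U)\|^2\le M|U|$. In (1), the quantity to be bounded is $\langle\pi(1_U)1_A,1_B\rangle$, where $\pi$ is the representation on $\ell^2(\Omega)$, and $\|\pi(1_U)\|\le\|\lambda(1_U)\|$. In (2), the number of solutions is $\|\lambda(1_U)1_V\|_2^2\le M|U||V|$. The last assertion follows from this by the Cauchy--Schwarz inequality.
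\end{proof}

\subsection{Sharpness}

The following examples lie in free groups. Metabelian subgroups of a free group are cyclic, so the examples apply in every group containing a non-abelian free group.

\subsubsection*{The exponent $1/2$ is optimal}
Let $a_1,\dots,a_m,t$ be free generators, let $l\ge2$, and put
\[
 S=\{a_it^j:1\le i\le m,\ 1\le j\le l\}.
\]
Suppose that a coset of a cyclic subgroup contains $u=a_it^j$ and $u'=a_{i'}t^{j'}$ with $i\ne i'$. The exponent sum of $a_{i'}$ in $u^{-1}u'$ is $1$, so this element generates the subgroup. For any $u''\in S$, the exponent sum of $a_{i'}$ in $u^{-1}u''$ is $0$ or $1$. So the coset contains no third element of $S$, and $\mu(S)=l$.

Let $\pi$ be the representation on the cosets of $\langle t\rangle$. Then
\[
 \|\lambda(1_S)\|\ge\|\pi(1_S)\delta_{\langle t\rangle}\|_2=l\sqrt m=\bigl(\mu(S)|S|\bigr)^{1/2}.
\]
Thus the factor $\mu(S)^{1/2}$ in Theorem~\ref{thm:haagerup} is attained for every value $\mu(S)\ge2$, by arbitrarily large sets. The uniform measure on $S$ has $\beta=1/m$ and norm at least $\beta^{1/2}$.

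\subsubsection*{The lower bound is optimal}
Give mass $\beta$ to the identity, and spread the remaining mass uniformly over $m$ free generators. By Haagerup's inequality the second part has norm at most $2/\sqrt m$. So the norm and the largest coset mass both tend to $\beta$ as $m\to\infty$.

\subsubsection*{The logarithm is necessary}
Let $\nu$ be the uniform measure on the sphere of radius $R\ge1$ in $F_2$. For $w\ne1$, the points $w^j$ have equal distance from the axis of $w$ and equally spaced projections to it. Hence $j\mapsto|gw^j|=d(g^{-1},w^j)$ takes each value at most twice, and $\beta(\nu)=2/(4\cdot3^{R-1})$. On the other hand, $\|\lambda(\nu)\|=(1+R/2)\,3^{-R/2}$ by \cite{Cohen}. This is comparable to $\beta(\nu)^{1/2}\log(e/\beta(\nu))$, so the exponent $c$ must be at least $1$.

\end{document}
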